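\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Finite time energy cascades]{Finite time energy cascades for NLS on $\T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic Schr\"odinger equation, focusing or defocusing, on the standard torus of large dimension. We show that its resonant system has a solution which starts from finitely many Fourier modes and blows up in finite time, in a self-similar way. As a consequence, some trigonometric polynomials of fixed degree and of size $\delta$ evolve under the full equation into peaks of height $\delta^{-1/\theta}$, with $\theta$ close to one, in the optimal time $O(\delta^{-2})$. The proof combines an asymptotic analysis of the resonances as the dimension grows with the circle method.
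\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with small solutions to
\begin{equation}\label{eq:nls0}
i\partial_t u+\Delta u=\lambda|u|^2u,\qquad x\in\T^d=(\R/2\pi\Z)^d,\quad \lambda\in\{-1,+1\}.
\end{equation}
For a datum $\delta u_0$ with $0<\delta\ll1$, division by $\delta$ leads to
\begin{equation}\label{eq:nls}
i\partial_t u+\Delta u=\lambda\eps|u|^2u,\qquad u(0)=u_0,\qquad \eps=\delta^2 .
\end{equation}
We identify a function $f$ on $\T^d$ with its Fourier coefficients $(f_j)_{j\in\Z^d}$, and write $\|f\|_W=\sum|f_j|$ for the norm of the Wiener algebra. In the slow time $\tau=\eps t$, the function $e^{-it\Delta}u$ is described by the \emph{resonant system}
\begin{equation}\label{eq:res}
i\partial_\tau a=\lambda\Tc(a,a,a),\qquad
\Tc(f,g,h)_j=\sum_{\substack{k,\ell\in\Z^d\\ k\cdot\ell=0}}f_{j+k}\,\overline{g_{j+k+\ell}}\,h_{j+\ell},
\end{equation}
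for as long as the solution of this system remains in $W$ \cite{CDS}.

Carles and Faou \cite{CF} used \eqref{eq:res} to show that a datum with five modes creates higher and higher frequencies before a time of order $1/\eps$. They follow the cascade up to frequencies $(\log 1/\eps)^{1/4-}$, and the new modes have amplitudes $\eps^\gamma$, $0<\gamma<1$. The solution stays bounded in $W$ on their time interval. They suggest that the dynamics changes in nature afterwards.

Large transfers of energy are now known to occur. Sobolev norms can be amplified by any factor \cite{CKSTT,GK}, and they can be unbounded, both for \eqref{eq:res} \cite{Hani} and, by a recent theorem of Chen \cite{Chen}, for \eqref{eq:nls0}. These constructions are two-dimensional, and an infinite cascade then takes an infinite slow time. Indeed, for $d\le3$ the conservation of the $H^1$ norm and the estimates of \cite{Bourgain} make smooth solutions to \eqref{eq:res} global. In high dimension there is no such obstruction, and one may ask whether a cascade can reach infinite frequencies in \emph{finite} slow time, and thereby drive an arbitrarily small solution out of the weakly nonlinear regime. This scenario has been observed numerically for the resonant system of anti-de Sitter space \cite{BMR}, and studied in solvable Hamiltonian models \cite{BG}. We prove that it occurs for \eqref{eq:nls0}.

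\begin{theorem}\label{theo:res}
There exists $d_0$ such that the following holds for $d\ge d_0$ and $\lambda=\pm1$. There are a trigonometric polynomial $u_0$ and $0<T<\infty$ such that the solution to \eqref{eq:res} with $a(0)=u_0$ is smooth on $[0,T)$ and blows up at time $T$.

More precisely, there are $\theta\in(1,3/2)$, $\nu\in\R$, $\beta,c_d>0$, and a continuous, rapidly decaying function $\Psi$ with $\Psi(0)=1$, such that, with $\alpha=d-1-\theta$ and $M=(T-\tau)^{-1/(2\theta)}$,
\begin{equation}\label{eq:profile}
\sum_{j\ne0}\Big|a_j(\tau)-c_d|j|^{-\alpha+2i\nu}\Psi\big((T-\tau)|j|^{2\theta}\big)\Big|\lesssim M^{1+\theta-\beta}.
\end{equation}
As $\tau\to T$, we have
\[
\|a(\tau)\|_{L^\infty}\asymp\|a(\tau)\|_W\asymp M^{1+\theta},\qquad
\|a(\tau)\|_{H^s}\gtrsim M^{s-\frac d2+1+\theta}\quad\text{for every }s.
\]
Moreover $\theta=1+(\sqrt{\pi/2}+o(1))\,d^{-1/2}$ as $d\to\infty$.
\end{theorem}

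Thus the modes of size $|j|$ are switched on around the time $T-|j|^{-2\theta}$, and their amplitudes follow a power law. For the full equation, we can follow the cascade until it stops being weakly nonlinear.

\begin{theorem}\label{theo:nls}
Let $d,\lambda,u_0,T,\theta$ be as above. For small $\delta>0$ there are trigonometric polynomials $u_0^\delta=u_0+O(\delta)$, with spectrum in a fixed finite set, and times $t_\delta=T\delta^{-2}+O(1)$, such that the solution to \eqref{eq:nls0} with datum $\delta u_0^\delta$ is smooth on $[0,t_\delta]$ and satisfies
\[
\|u(t_\delta)\|_{L^\infty}\asymp\delta^{-1/\theta},\qquad
\|u(t_\delta)\|_{H^s}\gtrsim\delta^{-(s-\frac d2+1)/\theta}\quad\text{for every }s.
\]
\end{theorem}

These data tend to zero in $C^\infty$ and in every analytic norm, while the solutions become arbitrarily large pointwise. The order of $t_\delta$ is optimal, since $\|u(t)\|_W=O(\delta)$ for $t\le c\delta^{-2}$. At time $t_\delta$, the height of the solution and its dominant frequency are both of order $\delta^{-1/\theta}$, so $\Delta u$ and $|u|^2u$ are of the same order. We do not prove that the solution to \eqref{eq:nls0} itself becomes singular, and we do not compute $d_0$.

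The proof has three parts.
\begin{itemize}
\item At high frequency, \eqref{eq:res} is close to the continuous resonant equation of Faou, Germain and Hani \cite{FGH}, derived in higher dimension by the circle method in \cite{BGHS}. When $d$ is large, independent directions are nearly orthogonal. For radial solutions, most resonant rectangles then have one corner near the origin, as in the cascade of \cite{CF}, and the equation is nearly of Riccati type.
\item The limiting equation has explicit exponential solutions. A slow rotation $|j|^{2i\nu}$ of the phases turns their oscillation into growth. For one choice of $(\theta,\nu)$, such a solution persists for large finite $d$.
\item We transfer this self-similar solution to the lattice. Up to a small error, the linearized operator is a fixed compact operator, acting on functions of a continuous variable and of an arithmetic one. Its unstable directions are then controlled through finitely many initial modes.
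\end{itemize}
The first two points appear to be new. Using compactness in place of spectral stability is a familiar idea in the study of blow-up; see e.g.\ \cite{MRRS}, where singular solutions to supercritical defocusing equations are obtained from large data by a different mechanism. A self-similar cascade in Fourier variables also underlies the complex singular solutions of Li and Sinai \cite{LS}.

\section{An approximation result}\label{sec:approx}

In this section $d\ge5$ and $\theta\in[1,3/2]$ are fixed, and $\alpha=d-1-\theta$. For $M\ge1$ we equip $H^d(\T^d)$ with the norm
\[
\|f\|_M^2=M^{2\alpha-d}\sum_j\varpi\Big(\frac{\max(|j|,1)}M\Big)^2|f_j|^2,\qquad \varpi(r)^2=r^{d-3}+r^{2d},
\]
and with the associated real inner product $\langle\cdot,\cdot\rangle_M$. The definition and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:norms}
\|f\|_M\le(M'/M)^{1/2}\|f\|_{M'}\quad(M'\le M),\qquad \|f\|_W\lesssim M^{1+\theta}\|f\|_M .
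\end{equation}
Since $\|\cdot\|_M$ is a combination of two Sobolev norms, we have, uniformly in $M$,
\begin{equation}\label{eq:tame}
\|f\bar gh\|_M\lesssim\|f\|_M\|g\|_\infty\|h\|_\infty+\|f\|_\infty\|g\|_M\|h\|_\infty+\|f\|_\infty\|g\|_\infty\|h\|_M .
\end{equation}

By Dirichlet's theorem, every real $t$ can be written as
\begin{equation}\label{eq:dir}
\frac t{2\pi}=\frac pq+\frac\eta{M^2},\qquad \gcd(p,q)=1,\quad 1\le q\le M,\quad|\eta|\le M/q .
\end{equation}
We use Weyl's estimate in the following form: if $g$ is smooth and supported in $\{|\xi|\le R\}$, $R\ge1$, then
\begin{equation}\label{eq:weyl}
\Big\|\sum_jg(j/M)e^{ij\cdot x-it|j|^2}\Big\|_{L^\infty_x}\lesssim R^{d}\|g\|_{C^{d+1}}\frac{M^d}{(q(1+|\eta|))^{d/2}} .
\end{equation}
For a product of one-dimensional cutoffs this is \cite[Lemma 3.18]{Bourgain}. The general case follows by cutting $g$ into pieces supported in unit cubes and expanding each piece in Fourier series.

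\begin{lemma}\label{lem:tri}
Uniformly in $M\ge1$,
\[
\|e^{it\Delta}f\|_{L^2([0,2\pi];L^\infty)}\lesssim M^\theta\|f\|_M,\qquad
\|\Tc(f,g,h)\|_M\lesssim M^{2\theta}\|f\|_M\|g\|_M\|h\|_M .
\]
\end{lemma}

\begin{proof}
Let $P_L$ be the Littlewood--Paley projectors. By \eqref{eq:weyl}, the kernel of $P_L^2e^{it\Delta}$ has norm $O(L^{d-2}\sum_qq^{1-d/2})=O(L^{d-2})$ in $L^1_tL^\infty_x$. The $TT^*$ argument yields $\|P_Le^{it\Delta}f\|_{L^2L^\infty}\lesssim L^{d/2-1}\|P_Lf\|_{L^2}$. Summing over dyadic $L$ gives the first bound. The second one follows from \eqref{eq:tame} and
\begin{equation}\label{eq:average}
\Tc(f,g,h)=\frac1{2\pi}\int_0^{2\pi}e^{-it\Delta}\big(e^{it\Delta}f\;\overline{e^{it\Delta}g}\;e^{it\Delta}h\big)\,dt .
\end{equation}
This identity holds because the $j$-th coefficient of the integrand is $\sum_{k,\ell}e^{2itk\cdot\ell}f_{j+k}\overline{g_{j+k+\ell}}h_{j+\ell}$.
\end{proof}

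We write $\Tc(f)=\Tc(f,f,f)$. Over one period of the linear flow, \eqref{eq:nls} acts as an Euler step for \eqref{eq:res}.

\begin{proposition}\label{prop:period}
For every $C_0$ there is $c>0$ with the following property. If $\eps M^{2\theta}\le c$ and $\|f\|_M\le C_0$, the solution to \eqref{eq:nls} with datum $f$ exists in $H^d$ on $[0,2\pi]$, and its value at time $2\pi$ is
\[
\Phi_\eps(f)=f-2\pi i\lambda\eps\,\Tc(f)+E_\eps(f).
\]
On this ball, for the norm $\|\cdot\|_M$, the map $E_\eps$ and its Lipschitz constant are $O((\eps M^{2\theta})^2)$.
\end{proposition}

\begin{proof}
Use the norm $\sup_t\|u(t)\|_M+M^{-\theta}\|u\|_{L^2L^\infty}$ on $[0,2\pi]$. By Lemma~\ref{lem:tri}, \eqref{eq:tame} and Minkowski's inequality, the free solution has norm $O(\|f\|_M)$, and the Duhamel term is a trilinear map of norm $O(\eps M^{2\theta})$. The Picard series therefore converges. Since $e^{2\pi i\Delta}=1$, its first two terms at time $2\pi$ are the ones displayed, and $E_\eps$ is the sum of the others.
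\end{proof}

\section{Resonances in large dimension}\label{sec:large}

In this section and the next, implicit constants are \emph{independent of $d$} unless otherwise stated, $d$ is large, and $\rho=d^{-1/2}$.

The continuous counterpart of $\Tc$ is
\[
\Cc(G)(\xi)=\mathfrak s\iint_{\R^{2d}}G(\xi+k)\overline{G(\xi+k+\ell)}G(\xi+\ell)\,\delta_0(2k\cdot\ell)\,dk\,d\ell,
\]
where $\delta_0$ is the Dirac mass and
\[
\mathfrak s=\sum_{q\ge1}\ \sum_{\substack{p\bmod q\\ \gcd(p,q)=1}}\Big(\frac{\gcd(2,q)}q\Big)^d\in(0,\infty).
\]
Let $G(\xi)=|\xi|^{2-d}F(|\xi|^2)$. Up to a constant, the measure $G\,d\xi$ is $F(\omega)\,d\omega$ times the uniform probability on the sphere $|\xi|^2=\omega$. Call $\xi_1,\xi_2,\xi_3$ the three arguments of $G$ above. Then $\xi=\xi_1-\xi_2+\xi_3$ and $2k\cdot\ell=|\xi|^2-|\xi_1|^2+|\xi_2|^2-|\xi_3|^2$. Testing against radial functions and rescaling, we obtain, with $\omega=|\xi|^2$ and some $C_d>0$,
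\begin{equation}\label{eq:radial}
\Cc(G)(\xi)=C_d\,|\xi|^{2-d}\,\omega\iint F(\omega x_1)\overline{F(\omega x_2)}F(\omega x_3)\,P(x)\,dx_2\,dx_3 .
\end{equation}
Here $x_1,x_2,x_3>0$ satisfy $x_1-x_2+x_3=1$, and $P(x)$ is the density at the point $1$ of $|\xi_1-\xi_2+\xi_3|^2$, when the $\xi_i$ are independent and uniform on the spheres $|\xi_i|^2=x_i$. It is symmetric in $x_1,x_3$. The same formula holds with three different radial functions.

\begin{lemma}\label{lem:P}
Assume $x_3\le x_1$, so that $x_1\ge1/2$. For some absolute $c>0$,
\begin{equation}\label{eq:Pbound}
P(x)\lesssim\begin{cases}
\sqrt{\dfrac d{x_2+x_3}}\exp\Big(-\dfrac{c\,d\,x_2^2}{x_2+x_3}\Big)&\text{if }x_1\le2,\\[2ex]
\sqrt d\;x_1^{-(d-3)/2}&\text{if }x_1\ge2.
\end{cases}
\end{equation}
If $x_3=U\in(0,1)$ and $y=x_2/\rho$ are fixed, then as $d\to\infty$,
\begin{equation}\label{eq:Plimit}
\rho P(x)\longrightarrow\frac1{\sqrt{8\pi U(1-U)}}\exp\Big(-\frac{y^2}{2U(1-U)}\Big).
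\end{equation}
\end{lemma}

\begin{proof}
The cosine of the angle between two independent uniform directions has density $q_d(X)=\gamma_d(1-X^2)_+^{(d-3)/2}$, where $\gamma_d\sim\sqrt{d/2\pi}$. In particular $q_d(X)\lesssim\sqrt d\,e^{-dX^2/4}$. Put $v=\xi_3-\xi_2$, so that $|v|^2=x_2+x_3-2\sqrt{x_2x_3}\,\Gamma$, where $\Gamma$ has density $q_d$. Conditioning on $v$ gives
\[
P(x)=\E\Big[\frac{q_d(X)}{2\sqrt{x_1}\,|v|}\Big],\qquad X=\frac{1-x_1-|v|^2}{2\sqrt{x_1}|v|}=\frac{\sqrt{x_2x_3}\,\Gamma-x_2}{\sqrt{x_1}\,|v|}.
\]
Since $\Gamma=O(\rho)$ in probability, $\sqrt dX\to-y/\sqrt{U(1-U)}$ in probability, and \eqref{eq:Plimit} follows.

Let $x_1\le2$, so that $x_2\le3$. On the event $\Gamma\le\frac12\min(1,\sqrt{x_2/x_3})$, we have $|v|^2\asymp x_2+x_3$ and $|X|\gtrsim x_2/\sqrt{x_2+x_3}$, which gives the stated bound. The complement has probability $\lesssim\exp(-cd\min(1,x_2/x_3))$, and $\min(1,x_2/x_3)\gtrsim x_2^2/(x_2+x_3)$. There we use $q_d\lesssim\sqrt d$, $|v|^2\ge(x_2+x_3)(1-|\Gamma|)$, $\E(1-|\Gamma|)^{-1}\lesssim1$, and the Cauchy--Schwarz inequality.

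Let $x_1\ge2$. If $|\xi_1+v|=1$, then $|v|\ge\sqrt2-1$, and the component of $\xi_1$ orthogonal to $v$ has length at most one. Thus $1-X^2\le1/x_1$, which gives the second bound.
\end{proof}

Consider the measure $P\,dx_2dx_3$ in the variables $(x_3,y)$, $y=x_2/\rho$. On $\{x_3\le x_1\le2\}$ its density is $O(x_3^{-1/2}e^{-cy^2/5})$. The region $\{x_1\le x_3\le 2\}$ is symmetric. The remaining region contributes an exponentially small amount to every moment of fixed order. By dominated convergence, the total mass tends to $1/4$. From now on, $\E$ denotes expectation for the normalized measure. We record two facts.
\begin{enumerate}
\item[(A)] As $d\to\infty$, the law of $(x_3,y)$ tends to that of $(U,\sqrt{U(1-U)}\,|N|)$, where $U$ is uniform on $(0,1)$ and $N$ is an independent standard Gaussian. The domination above allows us to pass to the limit in expectations of functions of polynomial growth.
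\item[(B)] The density of $\min(x_1,x_3)$ is bounded uniformly in $d$. To see this, integrate \eqref{eq:Pbound} separately over $x_2\le x_3$ and $x_2\ge x_3$.
\end{enumerate}

\section{A self-similar solution}\label{sec:profile}

\begin{proposition}\label{prop:profile}
For $d$ large and $\lambda=\pm1$, there are $\theta=1+(\sqrt{\pi/2}+o(1))\rho$, $\nu\in\R$, $c_d>0$ and $\Psi\in C([0,\infty))$ with $\Psi(0)=1$, such that all the functions $(z\partial_z)^n\Psi$ are bounded and rapidly decaying, and
\[
A(\tau,\xi)=c_d|\xi|^{-\alpha+2i\nu}\Psi\big((T-\tau)|\xi|^{2\theta}\big)
\]
solves $i\partial_\tau A=\lambda\Cc(A)$ for $\tau<T$, $\xi\ne0$. The profile $G=A(T-1,\cdot)$ satisfies $\int_{\R^d}G\ne0$.
\end{proposition}

\begin{proof}
By complex conjugation we may take $\lambda=1$. For parameters $\varphi\in[-\frac12,\frac12]$ and $b\in[1,2]$, set
\[
\theta=1+\rho b,\quad \nu=\frac{\pi/2+\varphi}{\log(1/\rho)},\quad \kappa=e^{i\varphi},\quad
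w=(x_1x_2x_3)^{\frac{\theta-1}2}\Big(\frac{x_1x_3}y\Big)^{i\nu}.
\]
All limits below are taken as $d\to\infty$, uniformly in $(\varphi,b)$. Since $\nu\to0$ and $\rho\log\rho\to0$, fact (A) gives $\E|w-1|^2\to0$. Define
\[
\Bc(f,g,h)(z)=\E\Big[w\,f(zx_1^\theta)\,\overline{g(zx_2^\theta)}\,h(zx_3^\theta)\Big].
\]
Insert $F(\omega)=c_d\,\omega^{(\theta-1)/2+i\nu}\Psi((T-\tau)\omega^\theta)$ in \eqref{eq:radial}, and note that $i\rho^{-i\nu}=-\kappa$. For the appropriate $c_d>0$, the equation becomes
\begin{equation}\label{eq:Psi}
\Psi'=-\kappa\Bc(\Psi,\Psi,\Psi).
\end{equation}
We look for a fixed point of $\Nc(\Psi)(z)=\kappa\int_z^\infty\Bc(\Psi,\Psi,\Psi)$ in the real Banach space $Y$ of continuous complex functions with $\|f\|_Y=\sup_{z\ge0}(1+z)^m|f(z)|<\infty$. The integer $m\ge4$ is an absolute constant, chosen in Step 3.

\smallskip
\noindent\emph{Step 1: the trilinear estimate.} We claim that
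\begin{equation}\label{eq:B}
|\Bc(f,g,h)(z)|\le C_m(1+z)^{-m-1}\|f\|_Y\|g\|_Y\|h\|_Y .
\end{equation}
We may assume $z\ge1$ and, by symmetry, restrict to $x_3\le x_1$. Put $J(x)=x^{(\theta-1)/2}(1+zx^\theta)^{-m}$. Then $J(x_1)\le C_mz^{-m}$ because $x_1\ge1/2$, while
\begin{equation}\label{eq:J}
J(x_2)\le z^{-\frac{\theta-1}{2\theta}},\qquad\int_0^\infty J(x_3)\,dx_3\lesssim z^{-\frac{\theta+1}{2\theta}}.
\end{equation}
The product of the last two bounds is $z^{-1}$, so \eqref{eq:B} follows from (B). Thus $\Nc$ is a cubic map on $Y$, bounded uniformly in $d$.

\smallskip
\noindent\emph{Step 2: an approximate solution.} Let $\kappa_d=\kappa\,\E w$ and $\Psi_0(z)=e^{-\kappa_dz}$. Then $\kappa_d\to\kappa$, so $\operatorname{Re}\kappa_d\ge1/2$. We have $\Bc(\Psi_0,\Psi_0,\Psi_0)=\E[we^{-z(\kappa_d+\rho D)}]$, where
\[
\rho D=\kappa_d(x_1^\theta+x_3^\theta-1)+\overline{\kappa_d}\,x_2^\theta .
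\]
Here $\operatorname{Re}(\kappa_d+\rho D)\ge1/8$. Since $x_1+x_3=1+\rho y$, we have $|D|\lesssim(1+y)(1+x_1+x_3)^2$, and for fixed $x_3=U$ and $y$,
\[
D\longrightarrow2y\cos\varphi+\kappa b\big(U\log U+(1-U)\log(1-U)\big).
\]
In the limit law of (A), the mean of $y$ is $\frac\pi8\sqrt{2/\pi}$ and the mean of the last bracket is $-1/2$. Hence
\[
\E[wD]\longrightarrow Z(\varphi,b):=\tfrac12\big(\sqrt{\pi/2}\,\cos\varphi-be^{i\varphi}\big).
\]
By Taylor's formula, $e^{-z(\kappa_d+\rho D)}=e^{-\kappa_dz}(1-\rho Dz)+O(\rho^2|D|^2z^2e^{-z/8})$. Setting $g_0(z)=\int_z^\infty\kappa z'e^{-\kappa z'}dz'$, we infer
\begin{equation}\label{eq:defect}
\Nc(\Psi_0)=\Psi_0-\rho Zg_0+o(\rho)\quad\text{in }Y.
\end{equation}

\smallskip
\noindent\emph{Step 3: the linearized operator.} Let $B_d$ be the differential of $\Nc$ at $\Psi_0$:
\[
B_dh(z)=\kappa\int_z^\infty\big(2\Bc(h,\Psi_0,\Psi_0)+\Bc(\Psi_0,h,\Psi_0)\big).
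\]
We show that for a suitable $m$ and for large $d$, the map
\[
\Lambda_d:(h,\zeta)\longmapsto\big(h-B_dh-\zeta g_0,\ h(0)\big)
\]
has a uniformly bounded inverse on $Y\times\C$.

Let $\|h\|_Y\le1$ and $z\ge1$. We have $\Bc(\Psi_0,h,\Psi_0)=O(e^{-z/8})$, and the region $x_3>1/m$ contributes $O(e^{-z/(2m^2)})$ to $\Bc(h,\Psi_0,\Psi_0)$. If $x_3\le1/m$, then $x_1\ge1-1/m$, so $J(x_1)\lesssim(1+z)^{-m}$ with a constant independent of $m$. The bounds \eqref{eq:J} also hold for $x^{(\theta-1)/2}|\Psi_0(zx^\theta)|$. Hence the integrand defining $B_dh$ is at most $C_1(1+z)^{-m-1}$ for $z\ge z_0(m)$, where $C_1$ is independent of $m$ and $d$. We fix $m\ge\max(4,2C_1)$, and obtain
\begin{equation}\label{eq:tail}
(1+z)^m|B_dh(z)|\le\tfrac12\|h\|_Y\qquad(z\ge z_0).
\end{equation}
By Ascoli's theorem, $B_d$ is then the sum of a compact operator and of an operator of norm at most $1/2$. So $\Lambda_d$ is Fredholm of index zero, and it suffices to bound it from below.

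Suppose that along a sequence $d\to\infty$ we have $\|h_d\|_Y+|\zeta_d|=1$ and $\Lambda_d(h_d,\zeta_d)\to0$. The functions $B_dh_d$ are uniformly Lipschitz. After extraction, the parameters converge, $\zeta_d\to\zeta$, and $h_d\to h\in Y$ locally uniformly, with $h(0)=0$. We pass to the limit using (A) and \eqref{eq:B}, and differentiate. This gives
\[
h'(z)+\frac{2\kappa}z\int_0^zh(z')e^{-\kappa(z-z')}dz'=-\zeta\kappa ze^{-\kappa z}.
\]
Multiply by $\kappa z^2-2z$ and integrate over $(0,\infty)$. The first term on the left gives $-2\int(\kappa z-1)h$. By Fubini's theorem, the second gives $2\int(\kappa z-1)h$. The right-hand side gives $-2\zeta/\kappa$. Hence $\zeta=0$. Then $|h'(z)|\le2\sup_{[0,z]}|h|$ and $h(0)=0$, so $h=0$. Together with \eqref{eq:tail}, this forces $\|h_d\|_Y\to0$, a contradiction.

\smallskip
\noindent\emph{Step 4: choice of the parameters.} We first solve
\[
\Psi=\Nc(\Psi)+\rho\zeta g_0,\qquad\Psi=\Psi_0+\rho h,\qquad h(0)=0 .
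\]
By \eqref{eq:B} and \eqref{eq:defect}, this reads $\Lambda_d(h,\zeta)=\Lambda_d(0,Z)+o(1)$. On bounded sets, the remainder also has Lipschitz constant $O(\rho)$. The contraction principle gives a unique solution in the ball $\|h\|_Y+|\zeta|\le10$, and $(h,\zeta)=(0,Z)+o(1)$.

For fixed $d$, the number $\zeta$ depends continuously on $(\varphi,b)$. Indeed, when the parameters converge, a subsequence of the solutions converges locally uniformly to a solution in the same ball, and that solution is unique. Now
\[
\operatorname{Re}Z=\tfrac12(\sqrt{\pi/2}-b)\cos\varphi,\qquad\operatorname{Im}Z=-\tfrac b2\sin\varphi .
\]
For large $d$, $\operatorname{Re}\zeta$ therefore has opposite signs on the sides $b=1$ and $b=2$, and $\operatorname{Im}\zeta$ has opposite signs on the sides $\varphi=\pm1/2$. By the Poincar\'e--Miranda theorem, $\zeta$ vanishes at some point, which must be $(0,\sqrt{\pi/2})+o(1)$. This solves \eqref{eq:Psi}, with $\Psi(0)=1$ and $\Psi\to e^{-z}$ in $Y$. The integral of $G$ is a positive multiple of $\int_0^\infty\omega^{(\theta-1)/2+i\nu}\Psi(\omega^\theta)\,d\omega$, which tends to $1$.

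\smallskip
\noindent\emph{Step 5: decay and smoothness.} We now fix $d$ and let constants depend on it. By \eqref{eq:Pbound}, $P\lesssim(x_2+x_3)^{-1/2}$ when $x_3\le x_1$. Moreover
\[
\iint J(x_2)J(x_3)(x_2+x_3)^{-1/2}dx_2\,dx_3\lesssim z^{-1-\frac1{2\theta}} .
\]
So for every $m'\ge m$, the bound $\Psi=O((1+z)^{-m'})$ implies $\Psi=\Nc(\Psi)=O((1+z)^{-m'-1/(2\theta)})$. Thus $\Psi$ decays rapidly. Finally, $z\partial_z$ obeys the Leibniz rule with respect to $\Bc$. Applying it repeatedly to $z\Psi'=-\kappa z\Bc(\Psi,\Psi,\Psi)$ gives the bounds on $(z\partial_z)^n\Psi$.
\end{proof}

\section{Back to the lattice}\label{sec:lattice}

From now on $d$, $\theta$, $\nu$ and $G$ are fixed as in Proposition~\ref{prop:profile}. For a function $\phi(\xi,j)$ on $(\R^d\setminus\{0\})\times\Z^d$, possibly independent of $j$, we define a sequence $\phi_M$ by
\[
(\phi_M)_j=M^{-\alpha+2i\nu}\phi(j/M,j)\quad(j\ne0),\qquad(\phi_M)_0=0 .
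\]
If $M=(T-\tau)^{-1/(2\theta)}$, then $A(\tau,j)=(G_M)_j$ for $j\ne0$. We use the time variable $\sigma=\log M$, in which \eqref{eq:res} becomes
\begin{equation}\label{eq:sigma}
\partial_\sigma a=\Fc_\sigma(a):=-2i\lambda\theta M^{-2\theta}\Tc(a),\qquad M=e^\sigma .
\end{equation}
By Lemma~\ref{lem:tri}, $\Fc_\sigma$ is a cubic map, uniformly bounded for $\|\cdot\|_M$.

\subsection{Consistency}
Let $G^R$ be $G$ times a smooth radial cutoff, supported in $\{1/R\le|\xi|\le R\}$ and equal to one on $\{2/R\le|\xi|\le R/2\}$. Its derivatives are bounded by powers of $R$. For every $n$,
\[
|G-G^R|+|\Cc(G)-\Cc(G^R)|\lesssim R^{-1/4}|\xi|^{-\alpha-1/4}(1+|\xi|)^{-n}.
\]
This is clear for the first term. For the second one, use \eqref{eq:radial}, $\max(x_1,x_3)\ge1/2$, and $\E[|w|x_i^{-1/8}]<\infty$, which follows from \eqref{eq:Pbound}. The function $\varpi(|\xi|)|\xi|^{-\alpha-1/4}$ is square integrable near zero. Therefore, uniformly in $M$,
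\begin{equation}\label{eq:trunc}
\|G_M\|_M\lesssim1,\qquad\|(G-G^R)_M\|_M+\|(\Cc(G)-\Cc(G^R))_M\|_M\lesssim R^{-1/4}.
\end{equation}

For $1\le Q\le M^{1/10}$ and $M$ large, we call \emph{major arcs} the disjoint intervals of times \eqref{eq:dir} with $q\le Q$ and $|\eta|\le Q$. Let $\mathfrak m$ be their complement in $\R/2\pi\Z$. By \eqref{eq:weyl},
\begin{equation}\label{eq:minor}
\int_{\mathfrak m}\|e^{it\Delta}G^R_M\|_\infty^2\,dt\lesssim R^CM^{2\theta}Q^{-1}.
\end{equation}

\begin{lemma}\label{lem:consistency}
There is $\beta_0>0$ such that $r_\sigma=\Fc_\sigma(G_M)-\partial_\sigma G_M$ satisfies $\|r_\sigma\|_M\lesssim M^{-\beta_0}$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:profile}, $r_\sigma$ is a constant multiple of $M^{-2\theta}\Tc(G_M)-(\Cc(G))_M$. By \eqref{eq:trunc}, replacing $G$ with $G^R$ costs $O(R^{-1/4})$. In \eqref{eq:average}, the set $\mathfrak m$ then contributes $O(R^C/Q)$, by \eqref{eq:tame} and \eqref{eq:minor}.

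On a major arc, we split $(k,\ell)$ into residue classes modulo $q$ and replace the Riemann sums with integrals. The mean of $e^{4\pi ipk\cdot\ell/q}$ over the classes is $(\gcd(2,q)/q)^d$. Since $2\alpha+2\theta+2=2d$, the major arcs contribute to the $j$-th coefficient $M^{-\alpha+2i\nu}$ times
\[
\sum_{q\le Q}\sum_p\Big(\frac{\gcd(2,q)}q\Big)^d\int_{-Q}^QI(\eta,j/M)\,d\eta+O\big((RQ)^C/M\big),
\]
where
\[
I(\eta,\xi)=\iint G^R(\xi+k)\overline{G^R(\xi+k+\ell)}G^R(\xi+\ell)e^{4\pi i\eta k\cdot\ell}\,dk\,d\ell .
\]
The phase is a non-degenerate quadratic form, so $|I|\lesssim R^C(1+|\eta|)^{-d}$. Completing the sum and the integral gives $\Cc(G^R)(j/M)$, up to $O(R^C/Q)$. All these terms vanish for $|j|>3RM$, and the single mode $j=0$ contributes $O(R^C/M)$ to the norm. Hence
\[
\|r_\sigma\|_M\lesssim R^{-1/4}+R^CQ^{-1}+(RQ)^CM^{-1}.
\]
We take $Q=R^{C+1}$, and for $R$ a small power of $M$.
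\end{proof}

\subsection{The linearized operator}
Let $\Lc_\sigma$ be the differential of $\Fc_\sigma$ at $G_M$. It acts on arbitrary sequences, so its limit must keep track of residue classes.

We call \emph{test function} a complex function $\phi(\xi,j)$ which is periodic in $j\in\Z^d$, and continuous with compact support in $\xi\in\R^d\setminus\{0\}$. For two test functions, $\langle\phi_M,\psi_M\rangle_M$ is a Riemann sum, which converges as $M\to\infty$ to
\[
\langle\phi,\psi\rangle=\operatorname{Re}\int\varpi(|\xi|)^2\,\operatorname{mean}_j\big(\phi(\xi,j)\overline{\psi(\xi,j)}\big)\,d\xi .
\]
Let $\Hc$ be the real Hilbert space obtained by completion. A \emph{test operator} is a finite sum $K=\sum_n\langle\cdot,\psi^n\rangle\phi^n$ built from test functions. Such operators are dense among the compact operators on $\Hc$. To $K$ we associate
\[
K_{M,M'}=\sum_n\langle\cdot,\psi^n_{M'}\rangle_{M'}\,\phi^n_M,
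\]
viewed as an operator from $\|\cdot\|_{M'}$ to $\|\cdot\|_M$. Since the Gram matrices converge, we have, as $M,M',M''\to\infty$,
\begin{equation}\label{eq:calculus}
\|K_{M,M'}\|\to\|K\|,\qquad\|K_{M,M'}K'_{M',M''}-(KK')_{M,M''}\|\to0 .
\end{equation}

\begin{lemma}\label{lem:compact}
There is a compact operator $\Lc$ on $\Hc$ such that for every $\gamma>0$, some test operator $K$ satisfies
\[
\|\Lc-K\|\le\gamma,\qquad\limsup_{\sigma\to\infty}\|\Lc_\sigma-K_{M,M}\|\le\gamma .
\]
\end{lemma}

\begin{proof}
It suffices to find test operators with the second property. By \eqref{eq:calculus}, they form a Cauchy family as $\gamma\to0$, and $\Lc$ is its limit.

Up to a constant factor, $\Lc_\sigma f=M^{-2\theta}(2\Tc(f,G_M,G_M)+\Tc(G_M,f,G_M))$. Replacing $G$ with $G^R$ changes this operator by $O(R^{-1/4})$. By \eqref{eq:tame}, \eqref{eq:minor} and Lemma~\ref{lem:tri}, removing $\mathfrak m$ from \eqref{eq:average} changes it by $O(R^CQ^{-1/2})$. We fix $R$, then $Q$, so that these errors are small. Constants may now depend on $R$ and $Q$. The remaining operator is
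\[
f\longmapsto M^{-d}\sum_{j'}\big(2K_1(j,j')f_{j'}+M^{4i\nu}K_2(j,j')\overline{f_{j'}}\big),
\]
where, with $t=2\pi(p/q+\eta/M^2)$,
\begin{align*}
K_1&=\sum_{q\le Q}\sum_p\int_{-Q}^QM^{-d}\sum_{n\in\Z^d}G^R\Big(\frac nM\Big)\overline{G^R\Big(\frac{n+j'-j}M\Big)}e^{2it(j'-j)\cdot(n-j)}d\eta,\\
K_2&=\sum_{q\le Q}\sum_p\int_{-Q}^QM^{-d}\sum_{n\in\Z^d}G^R\Big(\frac nM\Big)G^R\Big(\frac{j+j'-n}M\Big)e^{2it(j'-n)\cdot(n-j)}d\eta .
\end{align*}
These kernels vanish unless $|j-j'|\le2RM$ and $|j+j'|\le2RM$, respectively. Integration in $\eta$ gives
\[
|K_1|\lesssim\Big(1+\frac{|(j'-j)\cdot j|}{M^2}\Big)^{-1}\asymp\Big(1+\frac{|(j'-j)\cdot j'|}{M^2}\Big)^{-1},\qquad|K_2|\lesssim\Big(1+\frac{|j|^2}{M^2}\Big)^{-1}.
\]
For $L\ge1$, the proportion of vectors $|k|\le2RM$ with $|k\cdot j|\le LM^2$ is $O(LM/|j|+1/M)$. When $|j|\ge R'M$ and $R'\ge4R$, the weights at $j$ and $j'$ are comparable. By Schur's test, the part $|j|\ge R'M$ of the operator is therefore as small as we wish for $R'$ and $M$ large. We fix such an $R'$.

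For $|j|<R'M$, we split $n$ into residue classes modulo $q$. Up to $O(1/M)$, each kernel then equals a fixed continuous function of $(j/M,j'/M)$, which also depends periodically on $(j,j')$. Since $\varpi(|\xi'|)^{-2}$ is locally integrable, these bounded kernels define Hilbert--Schmidt operators. We approximate them in Hilbert--Schmidt norm by finite sums of products of test functions. On the lattice, the squared Hilbert--Schmidt norm of the difference is a Riemann sum converging to the corresponding integral. The factor $M^{4i\nu}$ is accounted for by the phase in the definition of $\phi_M$. This provides $K$.
\end{proof}

\subsection{A right inverse}
For $\beta\in\R$ and a function $f$ of $\sigma\ge\sigma_0$ with values in $H^d$, put
\[
[f]_\beta=\sup_{\sigma}e^{\beta(\sigma-\sigma_0)}\|f(\sigma)\|_{e^\sigma}.
\]

\begin{proposition}\label{prop:inverse}
For all $\beta\in[-3,1/4]$ outside a finite set, there is $C$ such that the following holds for all large $\sigma_0$. There is a real-linear operator $\Rc_\beta$ such that, whenever $[f]_\beta<\infty$, the function $v=\Rc_\beta f$ satisfies
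\[
\partial_\sigma v-\Lc_\sigma v=f\quad(\sigma\ge\sigma_0),\qquad[v]_\beta+[\partial_\sigma v]_\beta\le C[f]_\beta,
\]
and $v_j(\sigma_0)=0$ for $|j|>Ce^{\sigma_0}$.
\end{proposition}

\begin{proof}
For $\sigma\ge0$ let $S(\sigma)\phi(\xi,j)=e^{(\alpha-2i\nu)\sigma}\phi(e^\sigma\xi,j)$. As in \eqref{eq:norms}, $\|S(\sigma)\|\le e^{-\sigma/2}$ on $\Hc$. Both $S$ and its adjoint are strongly continuous and preserve test functions. If $M=e^\sigma\ge M'=e^{\sigma'}$, the definitions give
\[
\phi_{M'}=(S(\sigma-\sigma')\phi)_M,\qquad\langle f,\psi_M\rangle_M=\langle f,(S(\sigma-\sigma')^*\psi)_{M'}\rangle_{M'}.
\]
Hence, as maps acting on sequences,
\begin{equation}\label{eq:shift}
K_{M,M}=(KS(\sigma-\sigma'))_{M,M'} .
\end{equation}

Set $H(\sigma)=\mathbf 1_{\sigma\ge0}\,\Lc S(\sigma)$. It takes compact values and is norm-continuous on $[0,\infty)$. The transform $\widehat H(z)=\int e^{z\sigma}H(\sigma)\,d\sigma$, acting on the complexification of $\Hc$, is holomorphic for $\operatorname{Re}z<1/2$. It tends to zero at infinity in the strip $-3\le\operatorname{Re}z\le1/4$. By the analytic Fredholm theorem, $1-\widehat H(z)$ is invertible in this strip except at finitely many points. Let $\beta$ differ from their real parts.

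Wiener's lemma for operator-valued functions \cite{BP} states that $\delta_0$ minus an integrable function has a convolution inverse of the same form, provided its Fourier transform is invertible at every real point. Applied to $e^{\beta\sigma}H$, it gives $V\in L^1(\R,e^{\beta\sigma}d\sigma)$ with
\[
(\delta_0-H)*(\delta_0+V)=\delta_0 .
\]
The kernel $V$ is real by uniqueness of the inverse, and compact-valued because $V=H+H*V$. In general it is not supported in $[0,\infty)$.

For a kernel $X(\sigma)$ whose values are test operators, define
\[
\Op(X)f(\sigma)=\int X(\sigma-\sigma')_{e^\sigma,e^{\sigma'}}f(\sigma')\,d\sigma' .
\]
Let also $\mathcal If(\sigma)=\int_{-\infty}^\sigma f$, which is bounded for $[\cdot]_\beta$ by \eqref{eq:norms}. Given $\gamma\in(0,1)$, we choose compactly supported step functions $H',V'$, with finitely many test operators as values, within $\gamma$ of $H,V$ in $L^1(e^{\beta\sigma}d\sigma)$. We can arrange in addition that
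\begin{equation}\label{eq:LI}
\|\Lc_\sigma\mathcal I-\Op(H')\|\le\gamma
\end{equation}
on functions supported at sufficiently large times. To do so, replace $\Lc_\sigma$ by $K_{M,M}$ using Lemma~\ref{lem:compact}, discard large values of $\sigma-\sigma'$ using \eqref{eq:norms}, and apply \eqref{eq:shift}. On the remaining bounded interval, the test functions $S(\sigma)^*\psi^n$ have supports in a fixed compact set and vary continuously in the uniform norm. They can thus be frozen on short subintervals.

Extend $f$ by zero for $\sigma<\sigma_0$, and put $v=\mathcal I(1+\Op(V'))f$. This function vanishes for $\sigma\le\sigma_0-C$, where $C$ depends only on $V'$. The kernels $H'$, $V'$ and $H'*V'$ take values in a finite-dimensional space of test operators, so \eqref{eq:calculus} holds uniformly for them. Together with \eqref{eq:LI}, this gives, for $\sigma_0$ large,
\[
\partial_\sigma v-\Lc_\sigma v=(1-\Lc_\sigma\mathcal I)(1+\Op(V'))f=f+O\big(\gamma[f]_\beta\big)\quad\text{on }[\sigma_0,\infty),
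\]
with a constant depending only on $H$ and $V$. We fix $\gamma$ small and remove the error by a Neumann series. The bounds obtained are uniform in $\sigma_0$. Finally, $v(\sigma_0)=\int_{\sigma_0-C}^{\sigma_0}\Op(V')f$ has its spectrum in $\{|j|\le Ce^{\sigma_0}\}$, since test functions have compact support.
\end{proof}

\section{Proof of Theorems \ref{theo:res} and \ref{theo:nls}}

We fix $\beta\in(0,\min(\beta_0,1/4))$ and $\beta'\in(-2\theta,-\theta)$, both outside the exceptional set of Proposition~\ref{prop:inverse}. Write
\[
\Fc_\sigma(G_M+v)=\Fc_\sigma(G_M)+\Lc_\sigma v+\Qc_\sigma(v).
\]
On the unit ball of $\|\cdot\|_M$, Lemma~\ref{lem:tri} gives
\begin{equation}\label{eq:Q}
\|\Qc_\sigma(v)-\Qc_\sigma(v')\|_M\lesssim(\|v\|_M+\|v'\|_M)\|v-v'\|_M .
\end{equation}
We shall also use the following observation. By Riemann sums, $\|G_M\|_W\lesssim M^{1+\theta}$, and $|\sum_j(G_M)_j|\sim M^{1+\theta}|\int G|$. Moreover, on an annulus $|j|\asymp M$ where $G(j/M)\ne0$, the $\ell^2$ norm of $G_M$ is of order $M^{d/2-\alpha}$. In view of \eqref{eq:norms}, there is thus $c_1>0$ such that, for $M$ large and $\|f-G_M\|_M\le c_1$,
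\begin{equation}\label{eq:sizes}
\|f\|_{L^\infty}\asymp\|f\|_W\asymp M^{1+\theta},\qquad\|f\|_{H^s}\gtrsim M^{s-\frac d2+1+\theta}.
\end{equation}

\subsection{The resonant system}
Let $\sigma_0$ be large, $M_0=e^{\sigma_0}$ and $T=M_0^{-2\theta}$, so that $\sigma=\sigma_0$ corresponds to $\tau=0$. Let $v^\flat$ be the time-independent sequence $-\mathbf 1_{|j|>L}G_{M_0}$. By \eqref{eq:norms}, we may take $L$ so large that $[v^\flat]_\beta\le M_0^{-\beta_0}$.

The function $a=G_M+v$, with $v=v^\flat+\Rc_\beta f$, solves \eqref{eq:sigma} as soon as
\[
f=r_\sigma+\Lc_\sigma v^\flat+\Qc_\sigma(v^\flat+\Rc_\beta f).
\]
By Lemma~\ref{lem:consistency}, Proposition~\ref{prop:inverse} and \eqref{eq:Q}, the right-hand side is a contraction of a ball $[f]_\beta\le CM_0^{-\beta_0}$ when $\sigma_0$ is large. We obtain a solution to \eqref{eq:res} in $C([0,T);H^d)$ such that
\begin{equation}\label{eq:close}
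\|a-G_M\|_M\lesssim M_0^{-\beta_0}(M_0/M)^\beta .
\end{equation}
Its datum $u_0=\mathbf 1_{|j|\le L}G_{M_0}+(\Rc_\beta f)(\sigma_0)$ is a trigonometric polynomial. The solution is smooth on $[0,T)$, because $\|\Tc(a)\|_{H^s}\lesssim\|a\|_W^2\|a\|_{H^s}$ for $s\ge0$. Estimate \eqref{eq:profile} follows from \eqref{eq:close} and \eqref{eq:norms}, and the blow-up rates follow from \eqref{eq:sizes}. This proves Theorem~\ref{theo:res}.

\subsection{The Schr\"odinger equation}
We keep the solution $a=G_M+v$ just constructed, with $\sigma_0$ large enough for $\Rc_{\beta'}$ as well. Let $c_0>0$ be small and independent of $\eps$. Put $\tau_n=2\pi\eps n$, and let $n_*$ be the largest $n$ with $T-\tau_n\ge\eps/c_0$. Denote by $\sigma_n$ the value of $\sigma$ at $\tau_n$, and set $\sigma_*=\sigma_{n_*}$, $M_*=e^{\sigma_*}$. Then
\[
c_0/2\le\eps M_*^{2\theta}\le c_0,\qquad\sigma_{n+1}-\sigma_n\asymp\eps e^{2\theta\sigma_n}\quad(n<n_*).
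\]
We look for a continuous function $a^\eps$ on $[0,\tau_{n_*}]$ such that
\begin{equation}\label{eq:euler}
\partial_\tau a^\eps=\frac{\Phi_\eps(a^\eps(\tau_n))-a^\eps(\tau_n)}{2\pi\eps}\qquad\text{for }\tau_n<\tau<\tau_{n+1}.
\end{equation}
This implies $a^\eps(\tau_{n+1})=\Phi_\eps(a^\eps(\tau_n))$. Hence $a^\eps(\tau_n)$ is exactly the value at time $2\pi n$ of the solution to \eqref{eq:nls} with datum $a^\eps(0)$.

In the variable $\sigma$, equation \eqref{eq:euler} reads $\partial_\sigma a^\eps=\Fc_\sigma(a^\eps)+\mathcal E_\sigma(a^\eps)$, where, for $\sigma_n<\sigma<\sigma_{n+1}$,
\[
\mathcal E_\sigma(a^\eps)=\Fc_\sigma(a^\eps(\sigma_n))-\Fc_\sigma(a^\eps(\sigma))+\frac{\theta}{\pi\eps M^{2\theta}}E_\eps(a^\eps(\sigma_n)).
\]
Consider the norm $\sup_{[\sigma_n,\sigma]}(\|a^\eps\|_M+\|\partial_\sigma a^\eps\|_M)$. By Lemma~\ref{lem:tri} and Proposition~\ref{prop:period}, on bounded sets for this norm, both $\|\mathcal E_\sigma\|_M$ and the Lipschitz constant of $\mathcal E_\sigma$ are
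\begin{equation}\label{eq:E}
O(\eps M^{2\theta})=O\big(c_0e^{2\theta(\sigma-\sigma_*)}\big).
\end{equation}

We set $a^\eps=a+\Rc_{\beta'}f$, and solve
\[
f=\mathbf 1_{\sigma\le\sigma_*}\Big(\Qc_\sigma(v+\Rc_{\beta'}f)-\Qc_\sigma(v)+\mathcal E_\sigma(a+\Rc_{\beta'}f)\Big)
\]
in the norm $[f]_*=\sup_\sigma e^{\beta'(\sigma-\sigma_*)}\|f(\sigma)\|_M$. This norm is a constant multiple of $[f]_{\beta'}$, so Proposition~\ref{prop:inverse} holds for it with the same constant. Since $\beta'<0$, it dominates $\|f(\sigma)\|_M$ for $\sigma\le\sigma_*$. Since $\beta'+2\theta>0$, \eqref{eq:E} shows that the right-hand side is $O(c_0)$ at $f=0$. By \eqref{eq:Q}, \eqref{eq:close} and \eqref{eq:E}, its Lipschitz constant on a ball $[f]_*\le Cc_0$ is $O(M_0^{-\beta_0}+c_0)$. All constants are independent of $\eps$, $c_0$ and $\sigma_0$. For $\sigma_0$ large and $c_0$ small we obtain a fixed point, and
\begin{equation}\label{eq:final}
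\|a^\eps(\sigma)-a(\sigma)\|_M\lesssim c_0(M/M_*)^{|\beta'|},\qquad\sigma_0\le\sigma\le\sigma_* .
\end{equation}

We now fix $\sigma_0$ and $c_0$, and take $\eps=\delta^2$, so that $M_*\asymp\delta^{-1/\theta}$. Let $u_0^\delta$ be the value of $a^\eps$ at $\tau=0$. By Proposition~\ref{prop:inverse}, its spectrum lies in a fixed finite set. By \eqref{eq:final} and $|\beta'|>\theta$, we have $u_0^\delta=u_0+O(\delta)$. Set $t_\delta=2\pi n_*=T\delta^{-2}+O(1)$.

By Proposition~\ref{prop:period}, the solution $u$ to \eqref{eq:nls0} with datum $\delta u_0^\delta$ exists in $H^d$ on $[0,t_\delta]$, hence is smooth there, and $u(t_\delta)=\delta a^\eps(\tau_{n_*})$. If $c_0$ is small enough, \eqref{eq:close} and \eqref{eq:final} show that \eqref{eq:sizes} applies to $a^\eps(\tau_{n_*})$, with $M=M_*$, for small $\delta$. Since $\delta M_*^\theta\asymp1$, we conclude that
\[
\|u(t_\delta)\|_{L^\infty}\asymp M_*,\qquad\|u(t_\delta)\|_{H^s}\gtrsim M_*^{s-\frac d2+1}.
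\]
This proves Theorem~\ref{theo:nls}.

\begin{thebibliography}{99}

\bibitem{BG} A.~Biasi and P.~G\'erard, \emph{Energy cascades and condensation via coherent dynamics in Hamiltonian systems}, Comm. Math. Phys.

\bibitem{BMR} P.~Bizo\'n, M.~Maliborski and A.~Rostworowski, \emph{Resonant dynamics and the instability of anti-de Sitter spacetime}, Phys. Rev. Lett. \textbf{115} (2015), 081103.

\bibitem{BP} S.~Bochner and R.~S. Phillips, \emph{Absolutely convergent Fourier expansions for non-commutative normed rings}, Ann. of Math. \textbf{43} (1942), 409--418.

\bibitem{Bourgain} J.~Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations}, Geom. Funct. Anal. \textbf{3} (1993), 107--156.

\bibitem{BGHS} T.~Buckmaster, P.~Germain, Z.~Hani and J.~Shatah, \emph{Effective dynamics of the nonlinear Schr\"odinger equation on large domains}, Comm. Pure Appl. Math. \textbf{71} (2018), 1407--1460.

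\bibitem{CDS} R.~Carles, E.~Dumas and C.~Sparber, \emph{Multiphase weakly nonlinear geometric optics for Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{42} (2010), 489--518.

\bibitem{CF} R.~Carles and E.~Faou, \emph{Energy cascades for NLS on the torus}, Discrete Contin. Dyn. Syst. \textbf{32} (2012), 2063--2077.

\bibitem{Chen} X.~Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010), 39--113.

\bibitem{FGH} E.~Faou, P.~Germain and Z.~Hani, \emph{The weakly nonlinear large-box limit of the 2D cubic nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. \textbf{29} (2016), 915--982.

\bibitem{GK} M.~Guardia and V.~Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. \textbf{17} (2015), 71--149.

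\bibitem{Hani} Z.~Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. \textbf{211} (2014), 929--964.

\bibitem{LS} D.~Li and Ya.~G. Sinai, \emph{Blow ups of complex solutions of the 3D Navier--Stokes system and renormalization group method}, J. Eur. Math. Soc. \textbf{10} (2008), 267--313.

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. \textbf{227} (2022), 247--413.

\end{thebibliography}

\end{document}
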